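\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Dh}{|D|^{\frac12}}
\newcommand{\Dq}{|D|^{\frac14}}
\newcommand{\jb}[1]{\langle#1\rangle}

\title[Blow-up for weakly dispersive equations]{Finite time blow-up for weakly dispersive equations of critical order}
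\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth solutions of
\[
u_t+(Lu-u^2)_x=0
\]
can blow up in finite time when the symbol of $L$ equals $|\xi|^{1/2}$ up to a decaying remainder. This covers the $L^2$-critical fractional KdV equation, and the capillary-gravity Whitham equation with any positive surface tension. The singularity is a solitary wave whose height diverges. It can be produced with any mass above that of the ground state, and this threshold is sharp for blow-up of the energy norm.
\end{abstract}

\maketitle

\section{Introduction}
We study real-valued solutions on the line of
\begin{equation}\label{eq}
u_t+(Lu-u^2)_x=0,
\end{equation}
where $\widehat{Lu}=m\hat u$ for a real and even symbol $m$ of order $s$. Two examples guide us. One is the fractional KdV equation, $m(\xi)=|\xi|^s$. The other is the capillary-gravity Whitham equation,
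\begin{equation}\label{whitham}
m(\xi)=\Big((1+T\xi^2)\frac{\tanh\xi}{\xi}\Big)^{\frac12},\qquad T>0,
\end{equation}
which has the exact linear dispersion of water waves with surface tension, and for which $s=\frac12$. Smooth solutions conserve the mass and the energy,
\[
\int_\R u^2\,dx\qquad\text{and}\qquad \int_\R\Big(\frac12uLu-\frac13u^3\Big)dx .
\]

The solitary waves of these equations have been constructed by variational methods; see Frank and Lenzmann \cite{FL} for homogeneous symbols, and Arnesen \cite{Ar} and M{\ae}hlen \cite{Ma} for inhomogeneous ones. In \cite{Ma} they are found by minimizing a truncated energy at small fixed mass. The order $s=\frac12$ is critical for such problems: the energy is bounded below at every fixed mass when $s>\frac12$, while for $s=\frac12$ this holds only up to a threshold. We ask what the flow does above that threshold.

Klein and Saut \cite{KS} conjectured, with numerical support, that solutions of the fractional KdV equation are global for $s>\frac12$, and that a `nonlinear dispersive blow-up' occurs for $\frac13<s\le\frac12$. Computations for \eqref{whitham} are found in \cite{KLPS}. On the side of global existence, Molinet, Pilod and Vento reached $s>\frac67$ in \cite{MPV1} and $s>\frac23$ in \cite{MPV2}. On the side of blow-up, wave breaking is known for negative orders \cite{Hur,OP}, but there the solution stays bounded and solitary waves play no role.

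Blow-up through a concentrating solitary wave has been established for critical equations with stronger dispersion and higher powers. For the quintic KdV equation it is due to Merle \cite{Me} and to Martel and Merle \cite{MM}. Martel, Merle and Rapha\"el \cite{MMR} later found `exotic' rates, driven by a tail in the initial data. Kenig, Martel and Robbiano \cite{KMR} obtained blow-up in finite or infinite time for orders close to $2$, and Martel and Pilod \cite{MP} constructed a minimal mass blow-up solution, in the energy space, for the modified Benjamin--Ono equation. The last work and \cite{MMR} are the closest to ours. We know of no earlier proof of blow-up for \eqref{eq} with $s=\frac12$.

Our goal is to prove the blow-up conjecture at this critical order, for both of the examples above. Two features set the problem apart from those just mentioned. The Cauchy theory in \cite{MPV1,MPV2} does not reach the energy space $H^{\frac14}$, so we construct solutions that are smooth. Moreover, the solitary wave decays only like $|x|^{-\frac32}$, and the tails of its primitives just fail to be square integrable.

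\subsection{The assumption and the main theorem}
Our only assumption is the following.
\begin{enumerate}
\item[(A)] The symbol $m\colon\R\to\R$ is even and measurable, and
\[
m(\xi)=|\xi|^{\frac12}+r(\xi),\qquad |r(\xi)|\lesssim\jb{\xi}^{-1}.
\]
\end{enumerate}
Here $\jb\xi=(1+\xi^2)^{1/2}$. Let $Q>0$ be the even ground state of
\begin{equation}\label{Q}
\Dh Q+Q=Q^2
\end{equation}
(see Theorem \ref{thm:FL}), and set
\[
Q_\la(x)=\frac1\la Q\Big(\frac{x}{\la^2}\Big),\qquad M=\int_\R Q^2dx,\qquad I=\int_\R Q\,dx,\qquad A=\frac{I^2}{2M}.
\]
When $r=0$, each $Q_\la$ is a solitary wave of \eqref{eq}, with mass $M$ and velocity $-1/\la$. We write $H^\infty=\bigcap_kH^k$.

\begin{theorem}\label{main}
Assume (A), and let $z_0\in H^\infty$ be any real function that equals $Ae^x$ for all sufficiently negative $x$. Then there are $t_0>0$ and a solution $u\in C^\infty([-t_0,0);H^\infty)$ of \eqref{eq} of the form
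\[
u(t,x)=Q_{\la(t)}\big(x-\tau(t)\big)+z_0(x)+v(t,x),
\]
where, as $t\uparrow0$,
\begin{enumerate}[label=(\roman*)]
\item $\la(t)=|t|(1+o(1))$ and $\tau(t)=\log|t|+o(1)$,
\item $\|(t^2\partial_x)^kv(t)\|_{H^{1/2}}\lesssim|t|^{1-\delta}$ for every $k\ge0$ and $\delta>0$.
\end{enumerate}
In particular, $u$ blows up at $t=0$, with
\[
\|u(t)\|_{\infty}=\frac{\|Q\|_\infty+o(1)}{|t|},\qquad \|\Dq u(t)\|_2=\frac{\|\Dq Q\|_2+o(1)}{|t|^{1/2}} .
\]
\end{theorem}

The theorem applies to the capillary-gravity Whitham equation for every $T>0$. Indeed, the symbol \eqref{whitham} divided by $\sqrt T$ satisfies (A), and if $u$ solves the equation with that symbol, then $\sqrt Tu(\sqrt Tt,x)$ solves the original one.

The admissible $z_0$ are dense in $L^2$, and this freedom gives two consequences. In the first, part (ii) is the classical argument of Weinstein \cite{We}; we include it to show that (i) is sharp.

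\begin{corollary}\label{cor:mass}
Assume (A).
\begin{enumerate}[label=(\roman*)]
\item For every $M'>M$ there is an $H^\infty$ solution of \eqref{eq} with mass $M'$ whose $H^{\frac14}$ and $L^\infty$ norms tend to infinity in finite time.
\item An $H^\infty$ solution with mass less than $M$ is bounded in $H^{\frac14}$ on its whole interval of existence.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:inst}
For $m(\xi)=|\xi|^{\frac12}$ the solitary wave $Q$ is strongly unstable: for every $k$, each $H^k$-neighbourhood of $Q$ contains data in $H^\infty$ whose solution blows up in finite time.
\end{corollary}

\subsection{The method}
We reverse time and build the solution starting from the singularity. A narrow solitary wave then comes in from $x=-\infty$ and climbs the slope of a smooth background solution $z$ with $z(0)=z_0$. The slope drains a little mass from the wave, which responds by widening and leaving a shelf behind. The idea of driving a critical blow-up by a tail comes from \cite{MMR}, and that of placing it on a prescribed regular solution from Bourgain and Wang \cite{BW}.

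We use the \emph{position} $\tau$ of the wave as the evolution variable, and regard the time $t(\tau)$ as an unknown. The shelf then solves a transport equation with constant coefficients. The wave has the scale $\la=t'(\tau)$, and to leading order the balance of mass reads
\[
t'''(\tau)=A^{-1}z_0'(\tau)=e^\tau .
\]
Thus $t\approx e^\tau$, and the wave covers an infinite distance in a finite time.

The proof has three steps. In Section \ref{sec:approx} we find an approximate solution whose error is smaller than every power of $e^\tau$. We alternate between elliptic corrections near the wave and transport corrections away from it, in the spirit of Krieger, Schlag and Tataru \cite{KST}. In Sections \ref{sec:lin} and \ref{sec:high} we show that perturbations are amplified by at most a fixed power of $e^{-\tau}$. In Section \ref{sec:exact} a compactness argument, of the kind used in \cite{MP}, gives an exact solution.

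The second step is the delicate one. As in \cite{MM,MP}, the linearized energy has to be corrected by functionals related to $\int u\,dx$. At our order the slow decay of $Q$ causes a logarithmic loss in such corrections, and that loss would destroy the polynomial bound. We avoid it with a correction that is quadratic in the sense of convolution; see Lemma \ref{lem:energy}.

\subsection{A technical look at the assumption and the result}
No smoothness of $m$ is needed, nor any information on its shape at low frequencies. This is why weak and strong surface tension are treated alike. The decay of $r$ makes $\xi r(\xi)$ bounded, and keeps $r$ out of the leading equation for $t(\tau)$. About $Q$ we use only the results of \cite{FL}; in particular, no numerically verified spectral property enters.

Our solutions have width $\la^2\approx t^2$. By analogy with the quintic KdV equation, one expects generic blow-up solutions to have width of order $|t|$. We do not construct that regime, and we do not claim that ours is stable. Nor do we treat the supercritical part $\frac13<s<\frac12$ of the conjecture in \cite{KS}.

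\section{Preliminaries}
This section collects the facts we need on the ground state, and introduces the classes in which errors will be measured. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $\hat f(\xi)=\int e^{-iy\xi}f(y)\,dy$. The multiplier with symbol $r$ is called $R$, so that $L=\Dh+R$. We fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

Since $\partial_xL$ is skew-adjoint and commutes with derivatives, the standard energy method applies to \eqref{eq} (see for instance \cite{LPS}). Data in $H^\infty$ have a unique solution, which is smooth in time with values in $H^\infty$, and which can be continued as long as its $H^2$ norm is bounded.

\subsection{The ground state}
\begin{theorem}[Frank and Lenzmann \cite{FL}]\label{thm:FL}
Equation \eqref{Q} has an even positive solution $Q\in H^{\frac32}$, with $Q(y)\lesssim\jb y^{-\frac32}$, that maximizes
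\[
\|f\|_3^3\big/\big(\|f\|\,\|\Dq f\|^2\big),\qquad f\in H^{\frac14}\setminus\{0\}.
\]
The operator $\cL=1+\Dh-2Q$ on $L^2$ has exactly one negative eigenvalue, counted with multiplicity, and its kernel is spanned by $Q'$.
\end{theorem}

We call a smooth function $F$ a \emph{profile} if $|F^{(k)}(y)|\lesssim\jb y^{-\frac32-k}$ for all $k\geq0$. We put $F_\la(y)=\la^{-1}F(y/\la^2)$, a scaling that preserves the $L^2$ norm. Then
\begin{equation}\label{scaleder}
\la\partial_\la F_\la=-(F+2yF')_\la ,
\end{equation}
and the right-hand side is again a scaled profile. We set $Y=-(Q+2yQ')$, so that $\la\partial_\la Q_\la=Y_\la$. The symbol $Q'_\la$ always means $(Q')_\la$.

\begin{lemma}\label{lem:Q}
The function $Q$ is a profile, and
\begin{equation}\label{Yid}
\cL Y=Q,\qquad (Y,Q)=0,\qquad\int_\R Y\,dy=I .
\end{equation}
Moreover, there are $c,C>0$ such that every $f\in H^{\frac14}$ orthogonal to $Q'$ and $Y$ satisfies
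\begin{equation}\label{coercive}
(\cL f,f)\ge c\|f\|_{H^{1/4}}^2-C(f,Q)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Iterating \eqref{Q} gives $Q\in H^\infty$. We have $Q=\mathcal K*Q^2$, where $\mathcal K$ is the kernel of $(1+\Dh)^{-1}$. A dyadic decomposition of the symbol gives $\mathcal K\in L^1$ and $|\mathcal K^{(k)}(y)|\lesssim|y|^{-\frac32-k}$ for $|y|\ge1$. Suppose the profile bounds hold for the derivatives of $Q$ of order less than $k$, and let $S(\varrho)=\sup_{|y|\ge\varrho}|Q^{(k)}(y)|$. To estimate $Q^{(k)}(y)$, split $Q^2$ by the cutoff $\chi(4\cdot/|y|)$. Put the derivatives on $\mathcal K$ in the inner piece, and on the other factor in the outer piece. This yields
\[
S(\varrho)\lesssim\varrho^{-\frac32-k}+\varrho^{-\frac32}S(\varrho/4),\qquad\varrho\ge2 .
\]
As $S$ is bounded, finitely many iterations give $S(\varrho)\lesssim\varrho^{-\frac32-k}$.

The identities \eqref{Yid} follow by differentiating
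\begin{equation}\label{Qla}
Q_\la+\la\big(\Dh Q_\la-Q_\la^2\big)=0,\qquad\|Q_\la\|^2=M,\qquad\int_\R Q_\la\,dy=\la I
\end{equation}
at $\la=1$. Now let $f\ne0$ be orthogonal to $Q$, $Q'$ and $Y$. If $(\cL f,f)\le0$, then by \eqref{Yid} the form of $\cL$ is nonpositive on the three-dimensional span of $f,Y,Q'$, contradicting Theorem \ref{thm:FL}. So the form is positive on this orthogonal complement. It is a compact perturbation of the $H^{\frac14}$ inner product, and hence coercive there. Adding a multiple of $Q$ to $f$ gives \eqref{coercive}.
\end{proof}

\subsection{Asymptotic classes}
From now on
\[
h=e^\tau,
\]
and functions of $\tau$ are defined on some half-line $(-\infty,\tau_0]$, which we shrink when needed. A smooth function $f(\tau,y)$ belongs to $\cO^p_\sigma$ if
\[
\|\partial_\tau^j(h^2\partial_y)^kf(\tau)\|_{H^\sigma}\lesssim h^{p-\delta}\qquad\text{for all }j,k\ge0\text{ and }\delta>0 .
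\]
The class $\cO^p$ of functions of $\tau$ alone is defined in the same way. A function is \emph{flat} if it lies in these classes for all $p$. We also introduce
\[
\cT f(\tau,y)=\int_0^\infty f(\tau-w,y+w)\,dw,\qquad\text{so that}\qquad(\partial_\tau-\partial_y)\cT f=f .
\]

\begin{lemma}\label{lem:rules}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $\cO^p_\sigma\subset\cO^p_{\sigma-\theta}$ and $\cO^p_\sigma\subset\cO^{p-2\theta}_{\sigma+\theta}$ for $\theta\ge0$.
\item Functions in $\cO^p_{1/2}$ obey the defining bounds also in $L^\infty$. We have $\cO^p_{1/2}\cdot\cO^q_\sigma\subset\cO^{p+q}_\sigma$ for $\sigma\in\{0,\frac12\}$, and $(f,g)\in\cO^{p+q}$ for $f\in\cO^p_{\sigma}$, $g\in\cO^q_{-\sigma}$.
\item $\Dh$ maps $\cO^p_\sigma$ to $\cO^p_{\sigma-1/2}$, and $R$ maps it to $\cO^p_{\sigma+1}$.
\item $\cT$ maps $\cO^p_\sigma$ to $\cO^p_{\sigma+1}$ when $p>0$.
\item If $f_{n+1}-f_n\in\cO^{p+n}_\sigma$ for all $n\geq0$, there is an $f$ with $f-f_n\in\cO^{p+n}_\sigma$ for all $n$. The same holds in $\cO^p$.
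\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\jb\xi\lesssim h^{-2}\jb{h^2\xi}$. Part (ii) follows from (i) with small $\theta$, since $H^{\frac12+\theta}$ embeds in $L^\infty$ and is an algebra. Part (iii) is clear. For (iv), note that $\cT$ commutes with $\partial_\tau$, so $\|\partial_\tau^j\cT f\|_{H^\sigma}\lesssim h^{p-\delta}$. For $k\ge1$,
\[
\partial_y^k\cT f=\partial_\tau^k\cT f-\sum_{i<k}\partial_\tau^{k-1-i}\partial_y^if,
\]
whence $\|\partial_\tau^j\partial_y^k\cT f\|_{H^\sigma}\lesssim h^{p-\delta-2(k-1)}$. This is (iv). Part (v) is Borel's lemma: take $f=f_0+\sum_n\chi(h/h_n)(f_{n+1}-f_n)$ with $h_n\to0$ fast enough.
\end{proof}

The last preliminary result is a form of Kato's smoothing identity; compare \cite{KMR}.

\begin{lemma}\label{lem:kato}
Let $\psi,f\in H^\infty$ be real, and let $\varphi'=\psi^2$. Then
\[
2\big(\varphi f,\partial_y\Dh f\big)\le-\tfrac32\|\Dq(\psi f)\|^2+C\|\psi\|_{H^2}^2\|f\|_{H^{-1/4}}^2 .
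\]
\end{lemma}

\begin{proof}
The left-hand side equals $-([\partial_y\Dh,\varphi]f,f)$. In Fourier variables the commutator has the kernel
\[
\frac1{(2\pi)^2}\int_\R\frac{\xi|\xi|^{\frac12}-\xi'|\xi'|^{\frac12}}{\xi-\xi'}\,\hat\psi(\xi-\zeta)\hat\psi(\zeta-\xi')\,d\zeta .
\]
Replacing the quotient by $\frac32|\zeta|^{\frac12}$ gives the kernel of $\frac32\psi\Dh\psi$. The quotient is the mean of $\frac32|\cdot|^{\frac12}$ between $\xi'$ and $\xi$, so the replacement changes it by at most a constant times
\[
\jb\zeta^{-\frac12}\jb{\xi-\zeta}\jb{\zeta-\xi'}\lesssim\jb\xi^{-\frac14}\jb{\xi'}^{-\frac14}\jb{\xi-\zeta}^{\frac54}\jb{\zeta-\xi'}^{\frac54}.
\]
We conclude by Young's inequality, as $\|\jb\cdot^{\frac54}\hat\psi\|_1\lesssim\|\psi\|_{H^2}$.
\end{proof}

\section{An approximate solution}\label{sec:approx}
In this section we solve the equation up to a flat error. Until the end of Section \ref{sec:exact} we work with $w(t)=u(-t)$, that is, with
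\begin{equation}\label{rev}
w_t=(Lw-w^2)_x,\qquad t>0 .
\end{equation}
Let $z$ be the solution of \eqref{rev} with $z(0)=z_0$, on a short closed time interval. Given an increasing function $t(\tau)$, we put
\[
y=x-\tau,\qquad\la=t'(\tau),\qquad\rho=\la'/\la,\qquad Z(\tau,y)=z(t(\tau),\tau+y).
\]
As $\partial_t=\la^{-1}(\partial_\tau-\partial_y)$, the function $w=Z+W$ solves \eqref{rev} if and only if
\begin{equation}\label{Weq}
W_\tau=\partial_y\tilde g,\qquad\text{where}\quad\tilde g=W+\la\big((L-2Z)W-W^2\big).
\end{equation}

\subsection{The ansatz}
Let $q(\tau)=A^{-1}z_{xt}(0,\tau)$. This function is in $H^\infty$, so it tends to zero at $-\infty$ with all its derivatives. Let $J$ denote threefold integration from $-\infty$. On functions bounded by $h^p$, $p\ge\frac12$, it has norm at most $8$. On a half-line where $|q|\le\frac1{16}$, the series $\cJ=\sum_{n\ge0}(Jq)^nJ$ is therefore a right inverse of $\partial_\tau^3-q$. It maps $\cO^p$ to itself for $p\ge1$; the derivatives are estimated from the equation. The function $t_*=\cJ h$ satisfies $t_*=h+J(qt_*)$, and so
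\begin{equation}\label{tstar}
\partial_\tau^jt_*=h(1+o(1))\qquad\text{for all }j\ge0 .
\end{equation}

We call $(t,N)$ an \emph{admissible pair} if $t\in t_*+\cO^2$ and $N\in\cO^2_0$. Then $t$ also satisfies \eqref{tstar}. With such a pair we associate
\begin{gather*}
g^0=-\cT\partial_\tau Q_\la,\qquad g^1=-\cT N_\tau,\qquad g=g^0+g^1,\\
V=g+N,\qquad W=Q_\la+V .
\end{gather*}
The definition of $g$ is made so that
\begin{equation}\label{Wg}
W_\tau=g_y .
\end{equation}
It remains to arrange that $\tilde g=g$. Let $\cL_\la=1+\la\Dh-2\la Q_\la$, which is $\cL$ conjugated by the scaling $F\mapsto F_\la$. By \eqref{Qla},
\begin{equation}\label{gg}
\tilde g-g=\cL_\la N-\la\cN,\qquad\cN=(2Q_\la-\Dh)g+V^2+(2Z-R)W .
\end{equation}
With $\Pi_\la$ the orthogonal projection onto $Q'_\la$, we shall solve
\begin{equation}\label{Neq}
N=\la(\cL_\la+\Pi_\la)^{-1}\cN
\end{equation}
for $N$, and then choose $t$ so that $\Pi_\la N$ disappears.

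To iterate we must keep track of differences. Two admissible pairs \emph{agree to order} $n\ge0$ if
\[
t-\tilde t\in\cO^{1+n}\qquad\text{and}\qquad N-\tilde N\in\cO^{2+n}_0 .
\]
An expression in $(t,N)$ belongs to $\cR^p_\sigma$ if its values lie in $\cO^p_\sigma$, and if its values at two pairs agreeing to order $n$ differ by an element of $\cO_\sigma^{p+n}$. The scalar class $\cR^p$ is defined likewise. Parts (i)--(iv) of Lemma \ref{lem:rules} concern linear and bilinear operations, so they hold for these classes too. Clearly $t,\la\in\cR^1$, $\la^{-1}\in\cR^{-1}$, $\rho\in\cR^0$ and $N\in\cR^2_0$.

\begin{lemma}\label{lem:reg}
Let $F,G$ be profiles, and let $\zeta$ be $Z$ or $Z_y$. Then
\[
F_\la\in\cR^1_{-1/2},\quad\zeta\in\cR^0_{1/2},\quad\zeta F_\la\in\cR^1_0,\quad\int_\R\big(\zeta-\zeta|_{y=0}\big)F_\la G_\la\,dy\in\cR^2 ,
\]
and $(\cL_\la+\Pi_\la)^{-1}$ preserves $\cR^p_0$. Consequently,
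\begin{equation}\label{sizes}
g^0,V\in\cR^1_{1/2},\qquad g^1\in\cR^2_1,\qquad W\in\cR^1_{-1/2},\qquad\cN\in\cR^1_0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\widehat{F_\la}(\xi)=\la\hat F(\la^2\xi)$ with $\hat F$ bounded and rapidly decreasing. Hence $\|F_\la\|_{H^{-1/2}}\lesssim\la|\log\la|^{\frac12}$. Also
\[
\|F_\la\|_{L^2(|y|>1)}\lesssim\la^2,\qquad\int_\R|yF_\la G_\la|\,dy\lesssim\la^2 .
\]
Since $z(t,x)-z_0(x)$ is $t$ times a smooth $H^\infty$-valued function, we have for all $j,k$
\begin{equation}\label{Zbounds}
\|\partial_\tau^jZ\|_{H^k}\lesssim1,\qquad\sup_{|y|\le1}|\partial_\tau^j\partial_y^kZ|\lesssim h .
\end{equation}
These bounds give the sizes of the four expressions. By \eqref{scaleder}, the operators $\partial_\tau$ and $h^2\partial_y$ only produce expressions of the same kind. For two pairs agreeing to order $n$, the difference of the functions $Z$ is $O(h^{1+n-\delta})$ in every $H^k$, as are its $\tau$-derivatives. By \eqref{scaleder} again, the difference of the functions $F_\la$ is an average of scaled profiles with coefficients in $\cO^n$. This proves the first four claims.

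By Theorem \ref{thm:FL}, $\cL+\Pi_1$ is an isomorphism from $H^{k+\frac12}$ to $H^k$ for every $k\geq0$. So is $\cL_\la+\Pi_\la$, uniformly in $\la$, for the norms $\|\jb{\la^2D}^k\cdot\|$. All its $(\la\partial_\la)$-derivatives are bounded between the same spaces. The claim on the inverse follows from the formulas for the derivative and the difference of inverses.

Finally, \eqref{sizes} follows from Lemma \ref{lem:rules}. Here we use $Q_\la\in\cR^0_0$ and $N\in\cR^1_{1/2}$, and we write $ZW=ZQ_\la+ZV$.
\end{proof}

\subsection{The balance of mass}
A solution of \eqref{Weq} satisfies $(W,W_\tau)+\la\int Z_yW^2dy=0$. We now turn this into an equation for $t$. Define
\begin{align*}
P&=(Y_\la,g^0),\\
\cE&=(Y_\la,g^1)+\la\big(Y_\la,V^2+(2Z-R)W\big)+\tfrac12\big(\|V\|^2-\|g^0\|^2\big),\\
\cB&=\la\Big(\frac P\la\Big)'+\cE'+\la\int_\R Z_yW^2\,dy .
\end{align*}

\begin{lemma}\label{lem:balance}
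There is an expression $\cF\in\cR^2$ such that
\begin{equation}\label{Bform}
\cB=-\tfrac12I^2\la\,\big(t'''-qt-h-\cF\big).
\end{equation}
If \eqref{Neq} holds up to a flat error, then so does
\begin{equation}\label{Bmass}
\cB=(W,W_\tau)+\la\int_\R Z_yW^2\,dy .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The term $\cE$.} Lemma \ref{lem:reg} and $(Y,Q)=0$ give $(Y_\la,ZQ_\la)\in\cR^2$. By \eqref{sizes}, the pairings of $Y_\la\in\cR^1_{-1/2}$ with $g^1$, $V^2$, $ZV$ and $RW$ lie in $\cR^3$, $\cR^3$, $\cR^2$ and $\cR^2$. Since $V-g^0\in\cR^2_0$, also $\|V\|^2-\|g^0\|^2\in\cR^3$. Hence $\cE\in\cR^3$.

\emph{The term $P$.} Write $\Theta=\partial_\tau Q_\la=\rho Y_\la$, so that
\[
P=-\int_0^\infty\big(Y_{\la(\tau)},\Theta(\tau-w,\cdot+w)\big)\,dw .
\]
As $Y$ is even, $\int_0^\infty(Y_\la,Y_\la(\cdot+w))\,dw=\frac12(\la I)^2$. Therefore
\[
P+\tfrac12I^2\la\la'=\int_0^\infty\!\!\int_0^w\big(Y_{\la(\tau)},\Theta_\tau(\tau-w',\cdot+w)\big)\,dw'\,dw .
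\]
For profiles $F,G$ and $\tilde\la\lesssim\la$ we have
\[
|(F_\la,G_{\tilde\la}(\cdot+w))|\lesssim\la^2\tilde\la\,w^{-\frac32},
\]
because one of $|y|$ and $|y+w|$ is at least $w/2$. The double integral is thus bounded by $Ch^3\int_0^\infty w^{-\frac32}\min(w,1)\,dw\lesssim h^3$. As in the proof of Lemma \ref{lem:reg}, its derivatives and differences are integrals of the same form, with coefficients in $\cO^0$ and $\cO^n$ respectively. So $P\in-\frac12I^2\la\la'+\cR^3$.

\emph{The background.} Lemma \ref{lem:reg} gives $\int Z_yW^2dy\in Mz_x(t,\tau)+\cR^2$. Taylor's formula in $t$ gives $z_x(t,\tau)\in A(h+qt)+\cR^2$. Since $MA=\frac12I^2$ and $\la''=t'''$, we have proved \eqref{Bform}.

\emph{The identity \eqref{Bmass}.} Up to flat errors, \eqref{Neq} says that
\[
\cL_\la V=g+\la\big(V^2+(2Z-R)W\big)-\Pi_\la N .
\]
By \eqref{Yid} we have $(Q_\la,V)=(Y_\la,\cL_\la V)$, and $Y_\la$ is orthogonal to $Q'_\la$. Hence
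\[
\tfrac12\|W\|^2=\tfrac12M+P+\tfrac12\|g^0\|^2+\cE .
\]
From $g^0_\tau=g^0_y-\rho Y_\la$ we get $(g^0,g^0_\tau)=-\rho P$. Differentiating in $\tau$ now gives \eqref{Bmass}.
\end{proof}

\begin{proposition}\label{prop:approx}
There is an admissible pair for which $\tilde g-g$ and the right-hand side of \eqref{Bmass} are flat. For all $j\ge0$ it satisfies
\begin{equation}\label{sharp}
|\partial_\tau^j\widehat{g^0}(\tau,\xi)|\lesssim h\jb\xi^{-1},\qquad\|\partial_\tau^jg\|+\|\partial_\tau^jV\|\lesssim h .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal M(t,N)$ denote the right-hand side of \eqref{Neq}. By Lemma \ref{lem:reg}, $\mathcal M\in\cR^2_0$. Its dependence on $N$ is better than this. If $t$ is fixed and $N$ is changed by an element of $\cO_0^{2+n}$, then $g$ changes by an element of $\cO^{2+n}_1$, and $V$ and $W$ by an element of $\cO^{2+n}_0$. So $\cN$ changes by an element of $\cO^{2+n}_0$, and $\mathcal M$ by an element of $\cO^{3+n}_0$.

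Starting from $(t_*,0)$, define admissible pairs by
\[
t_{n+1}=t_*+\cJ\cF(t_n,N_n),\qquad N_{n+1}=\mathcal M(t_{n+1},N_n).
\]
Suppose two consecutive pairs agree to order $n$. The next increment of $t$ lies in $\cO^{2+n}$, since $\cF\in\cR^2$. Changing first $t$ and then $N$ in $\mathcal M$, we see that the next increment of $N$ lies in $\cO_0^{3+n}$. Thus the order of agreement increases by one at each step. Lemma \ref{lem:rules}(v) provides an admissible pair that agrees with $(t_n,N_n)$ to order $n$ for every $n$. For this pair $t-t_*-\cJ\cF$ and $N-\mathcal M$ are flat. By Lemma \ref{lem:balance}, both sides of \eqref{Bmass} are then flat.

By \eqref{gg}, $\tilde g-g$ equals $-\Pi_\la N$ up to a flat error. Integration by parts and \eqref{Wg} give
\[
(\tilde g-g,W_y)=\la\int_\R Z_yW^2\,dy+(W,W_\tau),
\]
which is flat. As $(Q'_\la,W_y)\in\la^{-2}\|Q'\|^2+\cO^0$, it follows that $\Pi_\la N$ is flat, and so is $\tilde g-g$.

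Lastly, $|\partial_\tau^j\hat\Theta|\lesssim h$, and
\[
\widehat{g^0}(\tau,\xi)=-\int_0^\infty e^{iw\xi}\hat\Theta(\tau-w,\xi)\,dw,\qquad i\xi\widehat{g^0}=\partial_\tau\widehat{g^0}+\hat\Theta .
\]
This proves the first bound in \eqref{sharp}. The second follows, since $g^1,N\in\cO^2_0$.
\end{proof}

We fix this pair for the rest of the paper and set $U=Z+W$. Note that there is no loss of $h^{-\delta}$ in \eqref{sharp}. Nor is there one in the following bounds, where the term $Q_\la$ dominates:
\begin{equation}\label{Ubounds}
\|\partial_\tau^j(h^2\partial_y)^kU\|+\|\partial_\tau^j(h^2\partial_y)^kW\|+h\|\partial_\tau^jU\|_\infty\lesssim1 .
\end{equation}
From \eqref{sharp} we also have $\|\partial_\tau^jW\|_{L^2(|y|>1)}\lesssim h$. Together with \eqref{Zbounds}, this gives
\begin{equation}\label{ZW}
\|(\partial_\tau^i\partial_y^kZ)\,\partial_\tau^jW\|\lesssim h\qquad\text{for all }i,j,k\ge0 .
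\end{equation}

\section{A polynomial bound for the linearized flow}\label{sec:lin}
A function $U+\eps$ solves \eqref{rev} if and only if
\begin{equation}\label{epseq}
\eps_\tau=\partial_y\cH\eps-\la\partial_y(\eps^2)+e,\qquad\cH=1+\la(L-2U),
\end{equation}
where $e=\partial_y(\tilde g-g)$ is flat. This section is devoted to the linear part of \eqref{epseq}.

\begin{proposition}\label{prop:lin}
There are $C_0>0$ and $\tau_0$ with the following property. Let $\tau_1<\tau_2\le\tau_0$, and let $\eps\in C^1([\tau_1,\tau_2];H^\infty)$ solve $\eps_\tau=\partial_y\cH\eps+f$ with $\eps(\tau_1)=0$. Then
\[
\|\eps(\tau)\|\lesssim\sup_{\tau_1\le\tau'\le\tau}e^{-C_0\tau'}\|f(\tau')\|_{H^1},\qquad\tau\in[\tau_1,\tau_2].
\]
\end{proposition}

Here and below, the constants do not depend on $\tau_1,\tau_2,\eps$ or $f$. We use the scaled energy norm
\[
\|\eta\|_*^2=\|\eta\|^2+h\|\Dq\eta\|^2,
\]
in which the form of $\cH$ is bounded.

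\subsection{Decomposition}
Differentiate the definition of $\tilde g$ in $y$ and in $\tau$. Up to flat errors this gives
\begin{equation}\label{Hmodes}
\cH W_y=W_\tau+2\la Z_yW,\qquad\cH W_\tau=g_\tau-\rho g+\rho W+2\la Z_\tau W .
\end{equation}
By \eqref{Wg} we deduce, again up to flat errors,
\begin{align*}
(\partial_\tau-\partial_y\cH)W_y&=-2\la\partial_y(Z_yW),\\
(\partial_\tau-\partial_y\cH)W_\tau&=\rho W_\tau-\rho W_y-2\la\partial_y(Z_\tau W).
\end{align*}
In $L^2$ we have
\begin{equation}\label{modes}
\la^2W_y=Q'_\la+o(1),\qquad W_\tau=Y_\la+o(1).
\end{equation}
Hence there are unique $C^1$ functions $a(\tau)$ and $b(\tau)$ such that
\[
\eps=h^{-1}(aW_y+bW_\tau)+\eta,\qquad(\eta,Q'_\la)=(\eta,Y_\la)=0 .
\]
We measure $\eps$ by
\[
X=\|\eta\|_*+|a|+|b|+h^{-1}|(W,\eta)|,\qquad\text{and set}\qquad X_f=X+h^{-1}\|f\|_{H^1}.
\]
The remainder $\eta$ satisfies
\begin{equation}\label{etaeq}
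\eta_\tau=\partial_y\cH\eta-\alpha W_y-\beta h^{-1}W_\tau+\partial_y(\zeta W)+\tilde f,
\end{equation}
where $\|\tilde f\|_{H^1}\lesssim hX_f$ and
\[
h\alpha=a'-a-\rho b,\qquad\beta=b'+(\rho-1)b,\qquad\zeta=2\la h^{-1}(aZ_y+bZ_\tau).
\]

\begin{lemma}\label{lem:mod}
We have $|\alpha|\lesssim X_f$, $|\beta|\lesssim h^{-1}X_f$ and $\|\cH\partial_y(\zeta W)\|\lesssim X$.
\end{lemma}

\begin{proof}
Pair \eqref{etaeq} with $F_\la$, for $F=Q'$ and $F=Y$. By orthogonality, $(\eta_\tau,F_\la)=-(\eta,\partial_\tau F_\la)=O(X)$. The terms $\partial_y\cH\eta$ and $\partial_y(\zeta W)$ contribute $O(h^{-2}X)$. By \eqref{modes} we get $h^{-2}|\alpha|+h^{-1}|\beta|\lesssim h^{-2}X_f$.

For the last bound, write
\[
\cH\partial_y(\zeta W)=\cH(\zeta_yW)+\zeta\cH W_y+\la[L,\zeta]W_y .
\]
Since $\|\zeta\|_{H^k}\lesssim X$, the first two terms are $O(X)$ by \eqref{Ubounds} and \eqref{Hmodes}. Assumption (A) implies $|m(\xi)-m(\xi')||\xi'|\lesssim\jb{\xi-\xi'}\jb{\xi'}^{\frac12}$. The third term is therefore at most $C\la X\|W\|_{H^{1/2}}\lesssim X$.
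\end{proof}

We shall find a quadratic form that is equivalent to $X^2$ and has derivative $O(X_f^2)$. The obstacle is the large coefficient $\beta$. Terms containing it must be recognized as total derivatives.

\subsection{Slow functions}
For a function $\Phi(\tau,y)$, put $\gamma_\Phi=h^{-1}(\Phi,W_\tau)$. We call $\Phi$ \emph{slow} if $\gamma_\Phi$ and $\gamma_\Phi'$ are bounded, and if
\[
|(\Phi,\eta)|\lesssim X,\qquad(\Phi,\eta)'=-\beta\gamma_\Phi+O(X_f).
\]
Sums of slow functions are slow, and so is $\rho$ times a slow function. Because $b'=\beta+O(X)$, the quantity
\[
p_\Phi=(\Phi,\eta)+\gamma_\Phi b
\]
then satisfies
\begin{equation}\label{slow}
p_\Phi'=O(X_f),\qquad2\beta(\Phi,\eta)=\big(2bp_\Phi-\gamma_\Phi b^2\big)'+O(X_f^2).
\end{equation}

\begin{lemma}\label{lem:slow}
The function $h^{-1}W$ is slow. So is every $\Phi$ with
\begin{equation}\label{slowcrit}
\|\partial_\tau^j\Phi\|+\|\partial_\tau^j\Phi_y\|_*\lesssim1,\qquad j=0,1 .
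\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{slowcrit}. By \eqref{Wg} we have $\gamma_\Phi=-h^{-1}(\Phi_y,g)$, and by \eqref{sharp} this is bounded along with its derivative. From \eqref{etaeq},
\[
(\Phi,\eta)'+\beta\gamma_\Phi=(\Phi_\tau,\eta)-(\Phi_y,\cH\eta-\alpha W+\zeta W)+(\Phi,\tilde f)=O(X_f).
\]

Now let $\Phi=h^{-1}W$. By Proposition \ref{prop:approx}, $\gamma_\Phi$ equals $-\la h^{-2}\int Z_yW^2dy$ up to a flat error. By \eqref{ZW} it is bounded along with its derivative. Moreover,
\[
(W,\eta)'+\beta h^{-1}(W,W_\tau)=(W_\tau-\cH W_y,\eta)+\tfrac12\int_\R\zeta_yW^2\,dy+(W,\tilde f).
\]
The right-hand side is $O(hX_f)$ by \eqref{Hmodes} and \eqref{ZW}. Dividing by $h$ completes the proof.
\end{proof}

\subsection{The corrected energy}
\begin{lemma}\label{lem:energy}
For every $\kappa>0$ there are a slow function $\Phi_*$ and a quadratic form $\mathfrak G(\eta)$, both depending on $\tau$, such that $|\mathfrak G|\le\kappa\|\eta\|^2$ and
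\[
\big((\cH\eta,\eta)-\mathfrak G\big)'=-2\beta(\Phi_*,\eta)+O(X_f^2).
\]
\end{lemma}

\begin{proof}
\emph{The energy.} We have $\cH_\tau=\rho(\cH-1)-2\la U_\tau$, so $(\cH_\tau\eta,\eta)=O(X^2)$ by \eqref{Ubounds}. Also $(\cH\eta,\partial_y\cH\eta)=0$ and $\|\cH W_y\|\lesssim1$. Thus \eqref{etaeq} and Lemma \ref{lem:mod} give
\[
(\cH\eta,\eta)'=-2\beta h^{-1}(\cH W_\tau,\eta)+O(X_f^2).
\]
By \eqref{Hmodes} and \eqref{ZW},
\[
h^{-1}\cH W_\tau=\rho h^{-1}W+\Psi^0+\Psi^1+O_{L^2}(h),\qquad\Psi^i=h^{-1}(g^i_\tau-\rho g^i).
\]
A function of size $O(h)$ in $L^2$ contributes $O(X_f^2)$, since $|\beta|\lesssim h^{-1}X_f$. The function $\Psi^1$ lies in $\cO^1_1$ and so satisfies \eqref{slowcrit}. For $\Psi^0$, \eqref{sharp} gives
\[
|\widehat{\Psi^0}|+|\partial_\tau\widehat{\Psi^0}|\lesssim\jb\xi^{-1}.
\]
Its frequencies $|\xi|\gtrsim h^{-2}$ are therefore $O(h)$ in $L^2$, and its bounded frequencies form a slow function.

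To describe what is left, fix $\theta>0$ such that $\hat Y\ge I/2$ on $[-2\theta,2\theta]$. For a large constant $K$, let
\[
\vartheta(\tau,\xi)=\big(1-\chi(\xi/K)\big)\chi(\la^2\xi/\theta).
\]
We have shown that
\begin{equation}\label{Hprime}
(\cH\eta,\eta)'=-2\beta\big(\rho h^{-1}W+\chi(D/K)\Psi^0+\Psi^1+\vartheta(D)\Psi^0,\eta\big)+O(X_f^2),
\end{equation}
where the first three functions in the pairing are slow.

\emph{The correction.} Recall that $\hat\Theta=\rho\la\hat Y(\la^2\xi)$. This function is real and even, and $\hat\Theta\simeq h$ on the support of $\vartheta$. Define a real function $\Gamma$ and the form $\mathfrak G$ by
\[
\hat\Gamma=\frac{h\,\vartheta\,\widehat{\Psi^0}}{\hat\Theta},\qquad\mathfrak G=(\Gamma,\eta*\eta)=\frac1{2\pi}\int_\R\overline{\hat\Gamma}\,\hat\eta^2\,d\xi .
\]
Then $|\hat\Gamma|+|\hat\Gamma_\tau|\lesssim\jb\xi^{-1}$ uniformly in $K$, and $\hat\Gamma$ is supported in $K\le|\xi|\lesssim h^{-2}$. Hence $|\mathfrak G|\lesssim K^{-1}\|\eta\|^2$, and we fix $K$ so that $|\mathfrak G|\le\kappa\|\eta\|^2$.

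We now insert \eqref{etaeq} in $\mathfrak G'=(\Gamma_\tau,\eta*\eta)+2(\Gamma,\eta*\eta_\tau)$. The symbol of $1+\la L$ is bounded on the support of $\hat\Gamma$, and so are $\xi\hat\Gamma$ and $\la U$. Thus
\[
\big|\big(\Gamma,\eta*\partial_y(\cH\eta-\alpha W+\zeta W)\big)\big|\lesssim X_f^2 .
\]
The terms with $\Gamma_\tau$ and $\tilde f$ obey the same bound. In the remaining term we write $W_\tau=\Theta+V_\tau$, and find
\[
h^{-1}(\Gamma,\eta*W_\tau)=\big(\vartheta(D)\Psi^0+\Psi^2,\eta\big),\qquad\widehat{\Psi^2}=h^{-1}\hat\Gamma\,\overline{\widehat{V_\tau}} .
\]
By \eqref{sharp}, both $\Psi^2$ and $\Psi^2_\tau$ are bounded in $H^1$. They have frequencies $|\xi|\lesssim h^{-2}$, so $\Psi^2$ satisfies \eqref{slowcrit}. We arrive at
\[
\mathfrak G'=-2\beta\big(\vartheta(D)\Psi^0+\Psi^2,\eta\big)+O(X_f^2).
\]
Subtracting this from \eqref{Hprime} removes $\vartheta(D)\Psi^0$. The lemma follows with $\Phi_*=\rho h^{-1}W+\chi(D/K)\Psi^0+\Psi^1-\Psi^2$.
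\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
The operator $\cH-\cL_\la=\la(R-2Z-2V)$ has norm $O(h)$ on $L^2$, and $(\eta,Q_\la)=(\eta,W)-(\eta,V)=O(hX)$. Rescaling \eqref{coercive}, we obtain a constant $\kappa>0$ such that
\[
(\cH\eta,\eta)\ge2\kappa\|\eta\|_*^2-ChX^2 .
\]
Apply Lemma \ref{lem:energy} with this $\kappa$. Let $p_*,p_0,p_1$ and $\gamma_*,\gamma_0,\gamma_1$ be the quantities $p_\Phi$ and $\gamma_\Phi$ for the slow functions
\[
\Phi_*,\qquad\Phi_0=\chi(y/\ell),\qquad\Phi_1=h^{-1}W,
\]
where the constant $\ell\in(0,1)$ will be small. For a large constant $B$, put
\[
\mathfrak F=(\cH\eta,\eta)-\mathfrak G+2bp_*-\gamma_*b^2+B(a^2+p_0^2+p_1^2).
\]
Lemma \ref{lem:energy}, \eqref{slow} and $a'=O(X_f)$ give $\mathfrak F'\lesssim X_f^2$.

We claim that $\mathfrak F\simeq X^2$. Only the lower bound needs proof, and in this paragraph the constants are independent of $\ell$ and $B$. By \eqref{Yid} and \eqref{sharp},
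\[
\gamma_0=h^{-1}(\Phi_0,\rho Y_\la+V_\tau)=I+o(1)+O(\ell^{\frac12}).
\]
So $\gamma_0\ge I/2$ when $\ell$ is small and $\tau_0$ is sufficiently negative. It follows that
\[
|b|\lesssim|p_0|+\ell^{\frac12}\|\eta\|,\qquad X\lesssim\|\eta\|_*+|a|+|p_0|+|p_1| .
\]
As $|2bp_*-\gamma_*b^2|\lesssim|b|X$, there is $c_1>0$ such that, for $B\geq\kappa$,
\[
\mathfrak F\ge c_1X^2+(B-\kappa)p_0^2-C|p_0|X-C(\ell^{\frac12}+h)X^2 .
\]
The claim follows on choosing $\ell$ small, $B$ large and $\tau_0$ sufficiently negative.

We now have $\mathfrak F'\le C\mathfrak F+Ch^{-2}\|f\|_{H^1}^2$ and $\mathfrak F(\tau_1)=0$. Since $\|\eps\|\lesssim h^{-3}X$, Gr\"onwall's inequality gives
\[
\|\eps(\tau)\|^2\lesssim e^{-6\tau}\int_{\tau_1}^\tau e^{C(\tau-\tau')}e^{-2\tau'}\|f(\tau')\|_{H^1}^2\,d\tau' .
\]
This implies the proposition with $2C_0=C+9$.
\end{proof}

\section{Bounds on higher derivatives}\label{sec:high}
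Proposition \ref{prop:lin} loses derivatives when it is applied to the nonlinear term. In this section we recover them. The usual energy estimate is too crude, as it involves $\la\|U_y\|_\infty\simeq h^{-2}$ in an exponential. We absorb this term by local smoothing.

\begin{proposition}\label{prop:high}
For each integer $k\ge2$ there is $C_k>0$ with the following property. Let $\eps$ be an $H^\infty$ solution of \eqref{epseq} on $[\tau_1,\tau_2]\subset(-\infty,\tau_0]$, with $\eps(\tau_1)=0$ and $\|\eps\|_{H^2}\le1$. Then
\[
\|\eps(\tau)\|_{H^k}\lesssim\sup_{\tau_1\le\tau'\le\tau}e^{-C_k\tau'}\big(\|\eps(\tau')\|+\|e(\tau')\|_{H^k}\big).
\]
\end{proposition}

\begin{proof}
The constants in this proof may depend on $k$. Let
\[
\psi=h^2U_y,\qquad\varphi=1+\int_{-\infty}^y\psi^2\,dy',\qquad\omega=\partial_y^k\eps,\qquad E=\int_\R\varphi\,\omega^2\,dy .
\]
By \eqref{Ubounds} we have $1\le\varphi\lesssim1$, $|\varphi_\tau|\lesssim1$ and $\|\psi\|_{H^2}\lesssim h^{-4}$. Differentiating \eqref{epseq} gives
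\[
\omega_\tau=\omega_y+\la\partial_y\Dh\omega-2\la(U+\eps)\omega_y-2(k+1)\la U_y\omega+F .
\]
The boundedness of $\partial_yR$, the Leibniz rule and the standard bound $\|\partial_y^{k+1}(\eps^2)-2\eps\omega_y\|\lesssim\|\eps_y\|_\infty\|\omega\|$ show that
\[
\|F\|\lesssim\|\omega\|+h^{-C}\|\eps\|_{H^{k-1}}+\|e\|_{H^k}.
\]
We multiply by $2\varphi\omega$ and integrate. The transport terms and the term with $U_y$ produce integrals of $\omega^2$ against multiples of
\[
\psi^2,\qquad\la(U+\eps)\psi^2,\qquad\la\varphi\eps_y,\qquad\la\varphi U_y .
\]
All four are $O(1+h^{-2}\psi^2)$, because $\la|U_y|\lesssim h^{-1}|\psi|$. Using Lemma \ref{lem:kato} for the dispersive term, we obtain
\[
E'\le-\tfrac32\la\|\Dq(\psi\omega)\|^2+Ch^{-2}\|\psi\omega\|^2+CE+Ch^{-C}\|\eps\|_{H^{k-1/4}}^2+C\|e\|_{H^k}^2 .
\]
By interpolation,
\[
Ch^{-2}\|\psi\omega\|^2\le\la\|\Dq(\psi\omega)\|^2+C'h^{-C'}\|\psi\omega\|_{H^{-1/4}}^2,
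\]
and $\|\psi\omega\|_{H^{-1/4}}\lesssim h^{-4}\|\eps\|_{H^{k-1/4}}$. Interpolating the last norm between $L^2$ and $H^k$, we conclude that
\[
E'\le CE+Ch^{-C}\|\eps\|^2+C\|e\|_{H^k}^2 .
\]
Gr\"onwall's inequality finishes the proof, as before.
\end{proof}

\section{Solutions from the approximate solution}\label{sec:exact}
We can now correct $U$ to an exact solution.

\begin{proposition}\label{prop:exact}
If $\tau_0$ is sufficiently negative, then \eqref{epseq} has a solution $\eps\in C^\infty((-\infty,\tau_0];H^\infty)$ with $\|\eps(\tau)\|_{H^k}\lesssim h^n$ for all $k$ and $n$.
\end{proposition}

\begin{proof}
For $\tau_1<\tau_0$, let $\eps$ solve \eqref{epseq} with $\eps(\tau_1)=0$. It is obtained by solving \eqref{rev} with the data $U(\tau_1)$. Apply Proposition \ref{prop:lin} with $f=e-\la\partial_y(\eps^2)$, and then Proposition \ref{prop:high} with $k=2$. As long as $\|\eps\|_{H^2}\le1$, we get
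\begin{equation}\label{boot}
\|\eps(\tau)\|_{H^2}\le C\sup_{\tau_1\le\tau'\le\tau}e^{-C_*\tau'}\big(\|\eps(\tau')\|_{H^2}^2+\|e(\tau')\|_{H^2}\big),
\end{equation}
with $C$ and $C_*$ independent of $\tau_1$. Since $e$ is flat, a bound $\|\eps\|_{H^2}\lesssim h^n$ with $n>C_*$ improves through \eqref{boot} to $\|\eps\|_{H^2}\lesssim h^{2n-C_*}$.

Take first $n=C_*+1$. If $\tau_0$ is sufficiently negative, the bound $\|\eps\|_{H^2}\le h^n$ improves to $\|\eps\|_{H^2}\le\frac12h^n$. By continuity, $\eps$ exists and obeys this bound on all of $[\tau_1,\tau_0]$. Repeating the improvement gives $\|\eps\|_{H^2}\lesssim h^n$ for every $n$, and Proposition \ref{prop:high} extends this to every $H^k$. All these bounds are uniform in $\tau_1$.

Now let $\tau_1\to-\infty$. By the equation, $\eps_\tau$ is bounded in every $H^k$ on compact intervals. Along a sequence, the solutions therefore converge locally uniformly with all their $y$-derivatives, and weakly in every $H^k$ for each $\tau$. The limit obeys the same bounds and solves \eqref{epseq}. It is locally Lipschitz in $\tau$ with values in every $H^k$, and hence smooth by the equation.
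\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $w=Z+Q_\la+V+\eps$ solves \eqref{rev}. By \eqref{tstar}, the map $\tau\mapsto t(\tau)$ is a diffeomorphism of $(-\infty,\tau_0]$ onto an interval $(0,t_0]$, with $\tau=\log t+o(1)$ and $\la=t(1+o(1))$. So $u(t)=w(-t)$ solves \eqref{eq} on $[-t_0,0)$, and (i) holds. The remainder $v$ is the sum of $z-z_0$ and a translate of $V+\eps$. Hence (ii) follows from the smoothness of $z$, from $V\in\cO^1_{1/2}$ and from Proposition \ref{prop:exact}. By (ii), $v(t)$ tends to zero in $H^{\frac12}\cap L^\infty$. The blow-up rates are thus those of $Q_\la$.
\end{proof}

\subsection{The mass threshold and instability}
It remains to prove the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:mass}]
In Theorem \ref{main}, $Q_\la(\cdot-\tau)$ tends weakly to zero in $L^2$. The conserved mass of $u$ is therefore $M+\|z_0\|^2$. Taking $z_0$ to be $Ae^x$ cut off smoothly at a suitable point, we can give $\|z_0\|$ any positive value. This proves (i).

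Pairing \eqref{Q} with $Y$ gives $\|Q\|_3^3=\frac32\|\Dq Q\|^2$. By Theorem \ref{thm:FL}, the energy of $u$ is then at least
\[
\frac12\Big(1-\frac{\|u\|}{\sqrt M}\Big)\|\Dq u\|^2-C\|u\|^2 ,
\]
and (ii) follows from the conservation of mass and energy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inst}]
Let $u$ be given by Theorem \ref{main}. Fix $t_1\in[-t_0,0)$, and let $\la$ and $\tau$ take their values at $t_1$. For the homogeneous symbol,
\[
\tilde u(t,x)=\la\,u(t_1+\la^3t,\tau+\la^2x)
\]
also solves \eqref{eq}, and it blows up at the finite time $|t_1|/\la^3$. Its initial value satisfies
\[
\|\tilde u(0)-Q\|_{H^k}=\|\jb{\la^2D}^k(z_0+v(t_1))\|\longrightarrow\|z_0\|\qquad\text{as }t_1\uparrow0,
\]
where $H^k$ is normed by $\|\jb D^k\cdot\|$. Since $\|z_0\|$ can be made arbitrarily small, the proof is complete.
\end{proof}

\end{document}
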